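\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsfonts, amsthm}

\newcommand{\epsi}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{quotedtheorem}{Theorem}
\renewcommand{\thequotedtheorem}{\Alph{quotedtheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{A polynomial lower bound for the equilateral number of normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B04; Secondary 46B20, 52A21, 52A40, 52C17}
\begin{abstract}
We prove that every $n$-dimensional normed space contains at least $cn^{1/3}/\log n$ equidistant points, where $c>0$ is an absolute constant. This improves the bound $e^{c\sqrt{\log n}}$ of Swanepoel and Villa. The proof combines Brouwer's fixed point theorem with volume and entropy estimates for configurations of diameter at most one. For spaces within bounded Banach-Mazur distance of $\ell_2^n$ we raise the exponent to $1/2$.
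\end{abstract}
\maketitle

\section{Notation}
The letter $c$ stands for a positive absolute constant whose value may change from one occurrence to the next. We work in a real normed space $X=(\R^n,\norm{\cdot})$, $n\geq2$, with unit ball $B$. A subset of $X$ is \emph{equilateral} if all distances between distinct points of it are equal, and $e(X)$ is the maximum cardinality of such a subset. We write $d(X,Y)$ for the Banach-Mazur distance and $\abs{A}$ for the Lebesgue measure of a set $A$. A \emph{convex body} is a compact convex set with non-empty interior.

For a convex body $C\subset X$ and a set $S$ of unordered pairs from $\{1,\dots,j\}$, define the convex body
\[
K_j(C,S)=\bigl\{(x_1,\dots,x_j)\in C^j:\norm{x_s-x_t}\leq1\text{ whenever }\{s,t\}\notin S\bigr\}\subset\R^{nj},
\]
and put $K_j(C)=K_j(C,\emptyset)$. A \emph{$b$-matching} is a set of $b$ disjoint pairs. By symmetry, $\abs{K_j(C,S)}$ is the same for all $b$-matchings $S$.

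The entropy of a random vector $\xi$ with density $p$ is $h(\xi)=-\E\log p(\xi)$. Conditional entropy and conditional mutual information are denoted by $h(\xi\mid\zeta)$ and $I(\xi;\xi'\mid\zeta)$; see \cite{CT} for their basic properties. We only take entropies of surjective linear images of a uniformly distributed point of a convex body. Such vectors have log-concave densities, by the Brunn-Minkowski inequality, and finite entropy.

\section{The main theorems}
Petty's conjecture \cite{Petty} asserts that $e(X)\geq n+1$. It was proved by Petty for $n\leq3$, by Makeev \cite{Makeev} for $n=4$, and recently for $n=5$ by Yang \cite{Yang}, who also reports an independent proof by Chalmers. Brass \cite{Brass} and Dekster \cite{Dekster} verified it when $d(X,\ell_2^n)\leq1+1/n$, so that $e(X)\to\infty$ with $n$ by Dvoretzky's theorem. As far as we know, the best bound valid in all spaces has been the following.
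\begin{quotedtheorem}[Swanepoel \& Villa \cite{SV}]\label{sv}
Every $n$-dimensional normed space $X$ satisfies $e(X)\geq e^{c\sqrt{\log n}}$.
\end{quotedtheorem}
Our main result replaces this by a power of $n$.
\begin{theorem}\label{main}
Every normed space $X$ of dimension $n\geq2$ satisfies
\[e(X)\geq c\,\frac{n^{1/3}}{\log n},\]
where $c>0$ is an absolute constant.
\end{theorem}
Theorem~\ref{sv} rests on the Alon-Milman theorem \cite{AM}, which supplies a subspace close to $\ell_2^k$ or $\ell_\infty^k$. We do not pass to a subspace, but study the volume of the set of all configurations of diameter at most $1$. The closest precedent for this is the work of Klartag and Moshe \cite{KM} on Dvoretzky's theorem. They obtain approximate isometries by applying the Brunn-Minkowski inequality and a union bound to the convex body of all contractions from $\ell_2^k$ to $X$. To get exactly equal distances we use Brouwer's theorem, as Brass and Swanepoel and Villa did. The outcome is that if $e(X)$ is small, then some of the constraints defining $K_j(C)$ have little effect on its volume.
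\begin{theorem}\label{matching}
Let $k$ be an integer with $e(X)<2k$, and let $N=\binom{4k}{2}$. Then for every convex body $C\subset X$, every $j\geq4k$ and every $k$-matching $S$ in $\{1,\dots,j\}$,
\[\abs{K_j(C,S)}\leq\bigl(3(nj+N+1)\bigr)^N\,\abs{K_j(C)}.\]
\end{theorem}
We first deduce Theorem~\ref{main} from this. Theorem~\ref{matching} makes $\log\abs{K_j(C)}$ an almost convex function of $j$, for every $C$. On the other hand, the entropy of the first $j$ points of a random configuration is concave in $j$, and translation invariance forces an amount of concavity proportional to $n$. A suitable choice of $C$ lets us compare the two functions.

After a linear change of coordinates, $\abs{B}=1$. Let $k=\lfloor e(X)/2\rfloor+1$, so that $k\leq e(X)<2k$. Let $N=\binom{4k}{2}$, and fix the parameters
\begin{gather*}
a=4k,\qquad r=\lceil\log_3(20a)\rceil,\qquad q=(4r+2)a,\qquad M=3q,\\
\Gamma=N\log\bigl(3(nM+N+1)\bigr),\qquad \Delta=\frac{M^2\Gamma}{k}+4a\sqrt{nM}.
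\end{gather*}
Our aim is to show that $n\leq20\Delta$. Write $f_C(j)=\log\abs{K_j(C)}$. The first step is the vertex-doubling argument familiar from extremal graph theory.

\begin{lemma}\label{convex}
For every convex body $C\subset X$ and every integer $s\geq0$ with $a+2s\leq M$,
\[2f_C(a+s)\leq f_C(a)+f_C(a+2s)+M^2\Gamma/k.\]
\end{lemma}
\begin{proof}
For $a\leq j\leq M$ and $0\leq b\leq k$, let $u(j,b)=\log\abs{K_j(C,S)}$, where $S$ is a $b$-matching. Such a matching extends to a $k$-matching, so Theorem~\ref{matching} gives
\begin{equation}\label{sandwich}
f_C(j)\leq u(j,b)\leq f_C(j)+\Gamma.
\end{equation}
Let $a<j<M$ and $b<k$, and let $S$ be a $b$-matching in $\{1,\dots,j-1\}$. For $x\in K_{j-1}(C,S)$ put $v(x)=\abs{C\cap\bigcap_{t<j}(x_t+B)}$. The integrals of $1$, $v$ and $v^2$ over $K_{j-1}(C,S)$ are the volumes of $K_{j-1}(C,S)$, $K_j(C,S)$ and $K_{j+1}(C,S\cup\{\{j,j+1\}\})$, respectively. By the Cauchy-Schwarz inequality,
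\[2u(j,b)\leq u(j-1,b)+u(j+1,b+1).\]
Average over $b$. With $U(j)=\frac1k\sum_{b=0}^{k-1}u(j,b)$ we get
\[2U(j)-U(j-1)-U(j+1)\leq\frac{u(j+1,k)-u(j+1,0)}{k}\leq\frac{\Gamma}{k}.\]
Hence the sequence $U(j)+\Gamma j^2/(2k)$, $a\leq j\leq M$, is convex, and
\[2U(a+s)\leq U(a)+U(a+2s)+s^2\Gamma/k.\]
By \eqref{sandwich} we have $f_C\leq U\leq f_C+\Gamma$. The lemma follows, since $s^2/k+2\leq M^2/k$.
\end{proof}

Now let $x_1=0$ and let $(x_2,\dots,x_M)$ be uniformly distributed in $K_{M-1}(B)$. This is a random $M$-tuple of diameter at most $1$, taken up to translation. Permuting the $M$ points and translating the new first point to $0$ is a linear map of determinant $\pm1$ that preserves $K_{M-1}(B)$. Therefore the distribution of the array $(x_s-x_t)_{s,t}$ is invariant under all permutations of $\{1,\dots,M\}$. Put
\[H_1=0,\qquad H_j=h(x_2,\dots,x_j),\qquad h_j=H_{j+1}-H_j=h(x_{j+1}\mid x_2,\dots,x_j).\]
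We have $h_1\leq\log\abs{B}=0$, conditioning does not increase entropy, and $K_{M-1}(B)$ contains $(B/2)^{M-1}$. Thus
\begin{equation}\label{monotone}
0\geq h_1\geq h_2\geq\dots\geq h_{M-1},\qquad H_M\geq-Mn\log2.
\end{equation}
For even $j$ with $2\leq j\leq M$, and $s=(M-j)/2$, we measure the concavity of $H$ on $[j,M]$ by
\begin{equation}\label{defect}
D(j)=2H_{j+s}-H_j-H_M=\sum_{i=j}^{j+s-1}(h_i-h_{i+s}).
\end{equation}
To pass between entropy and volume we need the following sharp form of an estimate of Bobkov and Madiman \cite{BM}.
\begin{quotedtheorem}[Nguyen, Wang; see \cite{FMW}]\label{varentropy}
If a random vector $\xi$ in $\R^m$ has a log-concave density $p$, then $\Var(\log p(\xi))\leq m$.
\end{quotedtheorem}

\begin{lemma}\label{upper}
If $j$ is even and $2\leq j<M-a$, then
\[D(j+a)\leq a(h_j-h_{j+a})+\Delta.\]
\end{lemma}
\begin{proof}
Let $s=(M-j-a)/2$. Condition on $(x_2,\dots,x_j)$, which almost surely lies in the interior of $K_{j-1}(B)$. Then $C_0=\bigcap_{t\leq j}(x_t+B)$ is a convex body, and $(x_{j+1},\dots,x_M)$ is uniformly distributed in $K_{M-j}(C_0)$. Let $\eta_i$ be the entropy of $(x_{j+1},\dots,x_{j+i})$ under this conditional distribution. It is a function of $(x_2,\dots,x_j)$, with $\E\eta_i=H_{j+i}-H_j$. Until the last step, all probabilities and densities are conditional.

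The points $x_{j+1},\dots,x_M$ have a common log-concave density $p$. Let $C$ be the closure of the convex set $\{p\geq\exp(-\eta_1-\sqrt{2nM})\}$. By Theorem~\ref{varentropy} and Chebyshev's inequality, each of these points lies outside $C$ with probability at most $1/(2M)$. In particular $C$ is a convex body. Since $\log\abs{C}\leq\eta_1+\sqrt{2nM}$ and $C\subset C_0$,
\[f_C(a)\leq a\eta_1+a\sqrt{2nM},\qquad f_C(a+2s)\leq f_{C_0}(M-j)=\eta_{M-j}.\]
The vector $\xi=(x_{j+1},\dots,x_{j+a+s})$ lies in $K_{a+s}(C)$ with probability at least $1/2$. By Theorem~\ref{varentropy} again, the density of $\xi$, evaluated at $\xi$, exceeds $\exp(-\eta_{a+s}+2\sqrt{nM})$ with probability at most $1/4$. Hence $\abs{K_{a+s}(C)}\exp(-\eta_{a+s}+2\sqrt{nM})\geq1/4$, that is,
\[f_C(a+s)\geq\eta_{a+s}-2\sqrt{nM}-\log4.\]
Insert these three estimates in Lemma~\ref{convex}. As $a\geq4$, we have $a\sqrt{2nM}+4\sqrt{nM}+2\log4\leq4a\sqrt{nM}$, so
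\[2\eta_{a+s}\leq a\eta_1+\eta_{M-j}+\Delta.\]
Taking expectations over $(x_2,\dots,x_j)$ gives
\[2H_{j+a+s}-H_M\leq H_j+ah_j+\Delta.\]
Finally, subtract $H_{j+a}$, which is at least $H_j+ah_{j+a}$ by \eqref{monotone}.
\end{proof}

The lower bound for $D$ comes from a case of the sharp Young inequality. Arias-de-Reyna, Ball and Villa \cite{ABV} used the same inequality to study distances between random points of a normed space.
\begin{quotedtheorem}[Beckner \cite{Beckner}, Brascamp \& Lieb \cite{BL}]\label{young}
If $p_1,p_2,p_3$ are probability densities on $\R^n$, then
\[\iint\bigl(p_1(u)\,p_2(v)\,p_3(u-v)\bigr)^{2/3}\,du\,dv\leq(\sqrt3/2)^n.\]
\end{quotedtheorem}
Suppose that $(u,v)$ has density $p$, and that $u$, $v$, $u-v$ have densities $p_1$, $p_2$, $p_3$. Applying Jensen's inequality to the logarithm of $(p_1(u)p_2(v)p_3(u-v))^{2/3}/p(u,v)$ gives the well-known entropy form of Theorem~\ref{young} (cf.\ \cite{CC}):
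\begin{equation}\label{entropic}
h(u,v)\leq\tfrac23\bigl(h(u)+h(v)+h(u-v)\bigr)-n\log(2/\sqrt3).
\end{equation}

\begin{lemma}\label{lower}
$D(q)\geq n\log(2/\sqrt3)$.
\end{lemma}
\begin{proof}
Split $x_1,\dots,x_{3q}$ into three consecutive blocks of $q$ points, with first points $y_1,y_2,y_3$. Let $Z_i$ be the list of differences $x_t-y_i$, where $x_t$ runs over the other points of the $i$th block. Put $Z=(Z_1,Z_2,Z_3)$, $u=y_2-y_1$ and $v=y_3-y_1$. Permutation invariance and changes of variables of determinant $\pm1$ show that
\[H_q=h(Z_1),\qquad H_{2q}=h(Z_1,Z_2,u)=h(Z_1,Z_3,v),\qquad H_{3q}=h(Z,u,v).\]
By the chain rule and the non-negativity of mutual information,
\begin{align*}
D(q)&=2H_{2q}-H_q-H_{3q}=I\bigl((Z_2,u);(Z_3,v)\mid Z_1\bigr)\\
&\geq I(u;v\mid Z)=h(u\mid Z)+h(v\mid Z)-h(u,v\mid Z).
\end{align*}
Permuting the blocks shows that $h(u\mid Z)=h(v\mid Z)=h(u-v\mid Z)$. Now apply \eqref{entropic} conditionally on $Z$ and take expectations.
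\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $0\leq t\leq r$ let $j_t=(4t+1)a$ and $\beta_t=a(h_{j_t}-h_{j_t+a})$. By \eqref{monotone}, $(M-2a)h_{2a}\geq H_M\geq-Mn\log2$. Since $M\geq18a$, this gives $h_{2a}\geq-n$, and so $\beta_0\leq an$.

Let $t<r$ and $j=j_t+a$. Then $s=(M-j)/2\geq q\geq4a$. All terms of the sum in \eqref{defect} are non-negative, and each of the first $3a$ is at least $h_{j+3a}-h_{j+4a}$. As $j+3a=j_{t+1}$, Lemma~\ref{upper} yields
\[3\beta_{t+1}\leq D(j_t+a)\leq\beta_t+\Delta.\]
Consequently $\beta_r\leq3^{-r}an+\Delta/2\leq n/20+\Delta/2$. Since $j_r+a=q$, Lemmas~\ref{lower} and~\ref{upper} give
\[n\log(2/\sqrt3)\leq D(q)\leq\beta_r+\Delta\leq\frac{n}{20}+\frac{3\Delta}{2}.\]
As $\log(2/\sqrt3)>0.14$, it follows that $n\leq20\Delta$.

We may assume that $k\leq n$, for otherwise $e(X)>n$. Then $M\leq ck\log n$ and $\Gamma\leq ck^2\log n$, so
\[n\leq c\Bigl(k^3\log^3n+\sqrt{nk^3\log n}\Bigr).\]
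Hence $e(X)\geq k\geq cn^{1/3}/\log n$.
\end{proof}

We still owe the proof of Theorem~\ref{matching}. It uses the maps that appear in Knothe's proof of the Brunn-Minkowski inequality.
\begin{quotedtheorem}[Knothe \cite{Knothe}]\label{knothe}
For convex bodies $K,L\subset\R^m$ there is a continuous map $T=(T^1,\dots,T^m):\interior K\to\interior L$ such that each $T^i(y)$ depends only on $y_1,\dots,y_i$, has a positive continuous derivative $\partial_iT^i$ with respect to $y_i$, and $\prod_{i}\partial_iT^i=\abs{L}/\abs{K}$ everywhere.
\end{quotedtheorem}
Let $T$ be a convex combination of such maps from $K$ to several bodies, all of the same volume $V$. Then $T$ has the same triangular form, and $\prod_i\partial_iT^i\geq V/\abs{K}$ by the arithmetic-geometric mean inequality. Changing variables one at a time, starting with $y_m$, we obtain
\begin{equation}\label{preimage}
\abs{T^{-1}(A)}\leq\abs{A}\,\abs{K}/V\qquad\text{for every Borel set }A\subset\R^m.
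\end{equation}

\begin{proof}[Proof of Theorem~\ref{matching}]
Let $m=nj$ and $K=K_j(C)$, and let $V$ be the common volume of the bodies $K_j(C,S)$ with $S$ a $k$-matching. Let $E$ be the set of all $N$ pairs from $\{1,\dots,4k\}$, and let $\cU$ be the family of subsets of $E$ that contain a $k$-matching. For each $S\in\cU$ choose a $k$-matching $S'\subset S$ and put $L_S=K_j(C,S')$, so that $\abs{L_S}=V$.

We first claim the following.
\begin{quote}
$(\ast)$ For any choice of points $p_S\in L_S$, $S\in\cU$, there is a chain $S_1\subsetneq\dots\subsetneq S_l$ in $\cU$ such that some convex combination of $p_{S_1},\dots,p_{S_l}$ lies in $K$.
\end{quote}
Let $P$ be the convex hull of all the $p_S$. For $x\in P$ and a pair $\alpha=\{s,t\}$, write $\ell_\alpha(x)=\norm{x_s-x_t}$. Put $R(x)=\max\{1,\max_{\alpha\in E}\ell_\alpha(x)\}$, and for $S\in\cU$ define the continuous function
\[w_S(x)=\max\Bigl\{0,\ \min_{\alpha\in E\setminus S}\ell_\alpha(x)-\max_{\alpha\in S}\ell_\alpha(x)\Bigr\},\]
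where the minimum over the empty set is taken to be $R(x)$. If $w_S(x)>0$, then $S=\{\alpha\in E:\ell_\alpha(x)<\rho\}$ for some $\rho\leq R(x)$. Hence the sets $S$ with $w_S(x)>0$ form a chain, and none of them contains a pair $\alpha$ with $\ell_\alpha(x)=R(x)$.

The set $S_0=\{\alpha\in E:\ell_\alpha(x)<R(x)\}$ belongs to $\cU$. Otherwise a maximal matching in $S_0$ would miss at least $2k$ of the indices $1,\dots,4k$. The corresponding points of $x$ would be at mutual distance $R(x)\geq1$, contrary to $e(X)<2k$. Since $w_{S_0}(x)>0$, the formula
\[\Phi(x)=\frac{\sum_{S\in\cU}w_S(x)\,p_S}{\sum_{S\in\cU}w_S(x)}\]
defines a continuous map $\Phi:P\to P$. By Brouwer's theorem it has a fixed point $x$. Suppose that $R(x)>1$, and choose $\alpha\in E$ with $\ell_\alpha(x)=R(x)$. Whenever $w_S(x)>0$ we have $\alpha\notin S$, and so $\ell_\alpha(p_S)\leq1$. By convexity $\ell_\alpha(x)=\ell_\alpha(\Phi(x))\leq1$, a contradiction. Thus $\ell_\alpha(x)\leq1$ for all $\alpha\in E$. The remaining constraints defining $K$ hold throughout $P$, so $x\in K$. This proves $(\ast)$.

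Next we round the coefficients. Fix $z_0\in C$ and let $z=(z_0,\dots,z_0)$. If $p\in L_S$, then all distances between the points of $p$ are at most $2$, because the two indices of a pair in the matching $S'$ are both constrained to any third index. Therefore $(p+z)/2\in K$, that is, $L_S\subset2K-z$.

Let $x=\sum_{i}\lambda_ip_{S_i}\in K$ be given by $(\ast)$. The chain has at most $N$ members, so there are integers $\nu_i\geq m\lambda_i$ with $\sum_i\nu_i=m+N$. Then
\[\sum_i\nu_ip_{S_i}=mx+\sum_i(\nu_i-m\lambda_i)p_{S_i}\in mK+N(2K-z),\]
and so
\begin{equation}\label{rounded}
\frac{1}{m+N}\sum_i\nu_ip_{S_i}\in K':=\frac{(m+2N)K-Nz}{m+N}.
\end{equation}
Note that $\abs{K'}\leq(1+N/m)^m\abs{K}\leq3^N\abs{K}$.

Call $\nu:\cU\to\{0,1,2,\dots\}$ a \emph{weighted chain} if its support is a chain and its values sum to $m+N$. A weighted chain is determined by the $N$ numbers $\sigma_\alpha=\sum_{S\ni\alpha}\nu(S)$, $\alpha\in E$. Indeed, $\nu(S)$ is the number of $t\in\{1,\dots,m+N\}$ for which $S=\{\alpha:\sigma_\alpha\geq t\}$. Hence there are at most $(m+N+1)^N$ weighted chains.

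Finally, let $T_S:\interior K\to L_S$ be the map of Theorem~\ref{knothe}, and for a weighted chain $\nu$ put $T_\nu=(m+N)^{-1}\sum_S\nu(S)T_S$. Given $y\in\interior K$, apply \eqref{rounded} with $p_S=T_S(y)$. It shows that $T_\nu(y)\in K'$ for some $\nu$. So the sets $T_\nu^{-1}(K')$ cover $\interior K$, and by \eqref{preimage},
\[\abs{K}\leq\sum_\nu\abs{T_\nu^{-1}(K')}\leq(m+N+1)^N\,3^N\,\abs{K}^2/V.\]
This is the required bound on $V$.
\end{proof}

\section{A better exponent near $\ell_2^n$}
For spaces at bounded distance from $\ell_2^n$, Swanepoel and Villa \cite{SV} obtained $cn^{1/3}$ equidistant points by passing to an almost Euclidean subspace and applying the Brass-Dekster theorem. One does better by controlling the norm only on the vectors that occur in the fixed point argument.

\begin{theorem}\label{euclid}
Every normed space $X$ of dimension $n\geq2$ satisfies
\[e(X)\geq\frac{c}{d(X,\ell_2^n)}\sqrt{\frac{n}{\log n}}.\]
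\end{theorem}

The control is provided by the following deviation inequality, which we quote in the form given in \cite[\S11.1]{Vershynin}.
\begin{quotedtheorem}[Schechtman \cite{Schechtman}]\label{deviation}
Suppose that $\norm{x}\leq b\norm{x}_2$ on $\R^n$. Let $G$ be an $n\times m$ matrix with independent standard Gaussian entries, and let $g$ be a standard Gaussian vector in $\R^m$. Then for every bounded $W\subset\R^m$,
\[\E\sup_{w\in W}\bigl\lvert\norm{Gw}-\E\norm{Gw}\bigr\rvert\leq cb\,\E\sup_{w\in W}\abs{\langle g,w\rangle}.\]
\end{quotedtheorem}

\begin{proof}[Proof of Theorem~\ref{euclid}]
Let $\rho=d(X,\ell_2^n)$ and $2\leq m\leq n$. Choose coordinates and rescale the norm so that $b\norm{x}_2/\rho\leq\norm{x}\leq b\norm{x}_2$ and $\E\norm{Gw}=\norm{w}_2$ for all $w$. Then $b\leq c\rho/\sqrt n$. Let $u_1,\dots,u_m$ be the standard basis of $\R^m$, let $\delta=1/(4m)$, and let
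\[W=\{u_j-u_i+v:1\leq i<j\leq m,\ \norm{v}_\infty\leq2\delta\}.\]
We have $\E\sup_{w\in W}\abs{\langle g,w\rangle}\leq c\sqrt{\log m}+2\delta m\leq c\sqrt{\log n}$. If $m$ is at most a sufficiently small constant times $\rho^{-1}\sqrt{n/\log n}$, then Theorem~\ref{deviation} gives a matrix $G$ with $\bigl\lvert\norm{Gw}-\norm{w}_2\bigr\rvert\leq\delta/5$ on $W$. Since $\norm{w}_2\leq2$ on $W$,
\begin{equation}\label{squares}
\bigl\lvert\norm{Gw}^2-\norm{w}_2^2\bigr\rvert\leq\delta\qquad\text{for all }w\in W.
\end{equation}

We now use the triangular parametrization of \cite{SV}. For $\epsi=(\epsi_{i,j})_{i<j}$ in the cube $Q=[-\delta,\delta]^{\binom m2}$, put $w_j=u_j+\sum_{i<j}\epsi_{i,j}u_i$. If $i<j$, then $w_j-w_i=u_j-u_i+v$, where $\norm{v}_\infty\leq2\delta$, $v_i=\epsi_{i,j}$ and $v_j=0$. Thus $w_j-w_i\in W$ and
\[\norm{w_j-w_i}_2^2=2-2\epsi_{i,j}+\norm{v}_2^2,\qquad\norm{v}_2^2\leq4m\delta^2=\delta.\]
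Together with \eqref{squares}, this shows that
\[\varphi_{i,j}(\epsi)=\epsi_{i,j}+\tfrac12\bigl(\norm{Gw_j-Gw_i}^2-2\bigr)\]
defines a continuous map $\varphi:Q\to Q$. At a fixed point, $Gw_1,\dots,Gw_m$ are at mutual distance $\sqrt2$. Hence $e(X)\geq m$ for every $m$ in the stated range. If there is no such $m$, the theorem follows from $e(X)\geq2$.
\end{proof}

\section{Concluding remarks}
A space with cotype $2$ constant $\kappa$ has a subspace of dimension at least $cn/\kappa^2$ within distance $2$ of a Euclidean space \cite{FLM}. By Theorem~\ref{euclid} it contains $c\kappa^{-1}\sqrt{n/\log n}$ equidistant points. This applies, with $\kappa$ bounded, to all subspaces of $L_1$.

Theorem~\ref{main} falls short of Petty's conjecture, which we can neither prove nor disprove. We do not know whether $e(X)\geq cn$, even under the assumption $d(X,\ell_2^n)\leq2$. The main loss in our argument occurs in Theorem~\ref{matching}: only $k$ constraints are removed, but the union bound involves one parameter for each of about $8k^2$ pairs. It would be interesting to avoid this loss and to reach the exponent $1/2$ in all spaces. See \cite{Survey} for a survey of related problems, and \cite{Frankl,Kobos} for stronger bounds in special classes of spaces.

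\end{document}
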